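\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Var}{Var}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\rd}{\mathrm d}
\newcommand{\sa}{\mathsf a}
\newcommand{\sH}{\mathsf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\hG}{\widehat G}

\title[Gibbs Characterization of the Airy$_\beta$ and KPZ Line Ensembles]{Gibbs Characterization of the Airy$_\beta$ and KPZ Line Ensembles, and Edge Universality for Inverse Square Repulsion}
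\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the stationary line ensembles that satisfy the Gibbs property of Dyson Brownian motion with $\beta>2$. Each is the Airy$_\beta$ line ensemble plus an independent constant. The same proof classifies those with the Gibbs property of the KPZ line ensemble. No moment, rigidity or extremality assumption is made. For $\beta=2$ the corresponding statement is the Okounkov--Sheffield conjecture, proved by Aggarwal and Huang. As an application, we consider area-tilted Brownian curves with a convex repulsion that decays as $g/r^2$, a model which is in general not solvable. We prove optimal edge rigidity, and convergence to the Airy$_\beta$ line ensemble with $\beta=1+\sqrt{1+4g}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{Preface}

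Dyson Brownian motion \cite{Dy} in a harmonic well is the diffusion
\begin{equation}\label{e:DBM}
\rd\lambda_i=\sqrt{2/\beta}\,\rd B_i+\sum_{j\ne i}\frac{\rd t}{\lambda_i-\lambda_j}-\frac{\lambda_i}{2}\,\rd t,\qquad 1\le i\le n.
\end{equation}
In equilibrium, the curves $n^{1/6}\lambda_k(n^{-1/3}t)-2n^{2/3}$ converge in law, locally uniformly, to the Airy$_\beta$ line ensemble $\cA^\beta=(\cA^\beta_k)_{k\ge1}$ \cite{La,GXZ,HZ}. The top curve has the Tracy--Widom $\beta$ distribution at each time.

The process \eqref{e:DBM} is also a Gibbs measure. Given everything else, finitely many curves on a time interval are Brownian bridges, reweighted by the well and by a pair potential proportional to $\beta(\beta-2)/r^2$. At $\beta=2$ the pair interaction reduces to non-intersection, which is the Brownian Gibbs property of \cite{CH1}. The KPZ line ensemble \cite{CH2}, whose top curve is the narrow wedge solution of the KPZ equation, obeys a similar rule with an exponential potential between neighbors. Such rules pass to scaling limits whether or not the model is solvable. One is therefore led to ask: \emph{does the Gibbs property determine the line ensemble?}

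For $\beta=2$, Okounkov and Sheffield predicted that it does among stationary ensembles, up to a vertical shift; see \cite{CH1}. Aggarwal and Huang proved this in \cite{AH2}, using their edge rigidity estimates from \cite{AH1} as one input. They deduced it from a stronger theorem, which only asks the top curve to be roughly parabolic.

For $\beta\neq2$ and for the KPZ line ensemble, the known characterizations need other data. Huang and Zhang \cite{HZ} characterize $\cA^\beta$ by the forward equation of its Stieltjes transform, together with a quantitative comparison to $\sqrt z$ in the remote past; see also \cite{HXX}. Bourgade and Huang \cite{BH} characterize its fixed time law by loop equations, for rational $\beta$. Dimitrov \cite{Di} shows that an ensemble with the KPZ Gibbs property is determined by the full law of its top curve. None of these inputs is available for a generic Gibbs measure.

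We answer the question for stationary ensembles, both for every $\beta>2$ and for the KPZ Gibbs property. We then use the answer to prove edge universality for curves with a general convex repulsion of inverse square decay. These model the steps bordering a crystal facet when the steps interact elastically. Physical arguments indicate that such forces move the statistics away from $\beta=2$ \cite{FPS,St}. To our knowledge, an Airy$_\beta$ limit for these models was known only when the repulsion is exactly $g/r^2$ and the trap is chosen so that the ground state is a $\beta$-ensemble.

Our starting point is the gap comparison \cite[Lemma 2.10]{AH1}: if two Dyson Brownian motions share their noise, then an ordering of their gaps persists. We drive two \emph{Gibbs measures} by the same noise. Their difference then solves an elliptic equation up to a martingale, and gap comparison becomes a Kato inequality. For stationary ensembles, it shows that sign changes of the gap difference are summable over the index of the curve. Comparing the unknown ensemble with the known ensembles of all curvatures therefore assigns a local curvature to its deep curves. The distribution function of this curvature has a bounded scaling limit, which a Liouville theorem forces to be constant. A barrier argument and Jensen's inequality identify the curvature, and the Kato inequality carries this information back to the top curve. We do not use \cite{AH2}.

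Several ingredients come from elsewhere. The drift representation of a path measure is due to F\"ollmer \cite{Fo}, and Newton's equation for that drift belongs to stochastic mechanics \cite{Za}. Uniqueness of gradient Gibbs measures through a common noise goes back to Funaki and Spohn \cite{FS}, who use an auxiliary Langevin time. Counting sign changes against a family of invariant measures is the method of Liggett \cite{Li} and Rezakhanlou \cite{Re}, and linearizing through level sets is the kinetic formulation of \cite{LPT}. Log-concavity of the ensembles studied here was exploited by Wu \cite{Wu}.

\subsection*{Notation}
A line ensemble is a sequence $X=(X_k)_{k\ge1}$ of random continuous functions on $\bR$. It is stationary if $X(\cdot+t)$ has the law of $X$ for every $t$. For stationary ensembles, an omitted time argument means $t=0$. We write $G_k=X_k-X_{k+1}$ for the gaps, $S_k=X_1+\dots+X_k$ for the partial sums, and $\Delta q_k=q_{k+1}-2q_k+q_{k-1}$. The operations $\wedge$ and $\vee$ act on sequences termwise. A \emph{cutoff} is a bounded $C^1$ function $\psi$ with $0\le\psi'\le1$, and $\Psi$ denotes a primitive of it. Constants $c,C>0$ may change from line to line.

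\subsection*{Organization}
The results are stated in Section \ref{s:results}. Section \ref{s:prelim} constructs the couplings and collects estimates on the Airy$_\beta$ and KPZ line ensembles. Section \ref{s:char} proves the characterization, and Section \ref{s:univ} proves rigidity and universality.

\subsection{Main Results}\label{s:results}

We treat two interactions $(w_{ij})_{i<j}$ together.
\begin{itemize}
\item[(C)] \emph{Calogero.} Fix $\beta>2$ and set $g=\beta(\beta-2)/4$. For all $i<j$, let $w_{ij}(r)=g/r^2$ if $r>0$ and $w_{ij}(r)=\infty$ otherwise. In this case we only consider strictly ordered ensembles for which $\sum_{j>1}(X_1-X_j)^{-2}$ is locally integrable in time, so that the weights below make sense.
\item[(T)] \emph{Toda.} Let $w_{i,i+1}(r)=e^{-r}$, and $w_{ij}=0$ for $j>i+1$.
\end{itemize}

\begin{definition}\label{d:gibbs}
Let $s>0$. A line ensemble $X$ is \emph{Gibbs with tilt $s$} if the following holds for every box $\Lambda=\{1,\dots,K\}\times(a,b)$. Given $X$ outside $\Lambda$, the law of $X$ in $\Lambda$ has density proportional to
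\begin{equation}\label{e:gibbs}
\exp\bigg(-\int_a^b\sum_{i\le K}\Big(sX_i+\sum_{j>i}w_{ij}(X_i-X_j)\Big)\rd t\bigg)
\end{equation}
with respect to $K$ independent standard Brownian bridges with the given endpoints.
\end{definition}

By the Cameron--Martin formula, this says that $X_k(t)-st^2/2$ obeys the same rule without the linear term. That is the form used in \cite{CH1,CH2,AH2}. Let $\mathcal H^{\mathsf T}$ be the KPZ line ensemble whose top curve is the narrow wedge solution at time $\mathsf T$; its spatial variable is our $t$. Define the \emph{reference ensembles} by
\[
Y_k^s(t)=c_s\,\cA_k^\beta\Big(\frac{\beta t}{2c_s^2}\Big),\quad c_s=\Big(\frac{\beta^2}{8s}\Big)^{1/3},\quad\text{in case (C)};
\qquad
Y^s_k(t)=\mathcal H^{1/s}_k(t)+\frac{st^2}2\quad\text{in case (T)}.
\]

\begin{thm}\label{t:main}
In either case, fix $s_*>0$. A stationary line ensemble is Gibbs with tilt $s_*$ if and only if it has the law of $(Y_k^{s_*}+\zeta)_{k\ge1}$, where $\zeta$ is a real random variable independent of $Y^{s_*}$.
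\end{thm}

In particular, the Airy$_\beta$ and KPZ line ensembles are determined by stationarity, the Gibbs property, and the law of the top curve at one point.

\begin{remark}
Stationarity is essential to our proof. We do not obtain the analog of the nonstationary theorem of \cite{AH2}. We also do not treat $\beta<2$, where the pair potential is attractive.
\end{remark}

The application concerns the following class of repulsions.

\begin{assumption}\label{a:w}
The function $w\in C^2((0,\infty))$ satisfies $w''(r)\ge cr^{-4}$ for some $c>0$ and all $r>0$, and $r^2w(r)\to g\in(0,\infty)$ as $r\to\infty$.
\end{assumption}

For $n\ge1$ and $\lambda>0$, set $x_{n+1}=0$ and consider the operator
\[
-\frac12\sum_{i\le n}\partial_{x_i}^2+W(x),\qquad W(x)=\lambda\sum_{i\le n}x_i+\sum_{1\le i<j\le n+1}w(x_i-x_j),
\]
with Dirichlet conditions on $\{x_1>\dots>x_n>0\}$. Let $\Omega$ be its positive ground state. Let $x(t)$ be the stationary process whose law on each $[a,b]$ is proportional to $\Omega(x(a))\Omega(x(b))\exp(-\int_a^bW)$ times Wiener measure with Lebesgue initial distribution. It describes $n$ repelling curves above a wall, under an area tilt $\lambda$.

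\begin{thm}\label{t:univ}
Adopt Assumption \ref{a:w}, and suppose $n\le\lambda^{-2}$. There is a constant $C=C(w)$ such that
\begin{equation}\label{e:rigid}
\bP\big(|x_1(0)-\bE x_1(0)|\ge y\lambda^{-1/3}\big)\le Ce^{-y/C},\qquad y\ge0.
\end{equation}
Moreover, let $Y^1$ be the reference ensemble of case (C) with $\beta=1+\sqrt{1+4g}$. As $n\to\infty$,
\[
\lambda^{1/3}\big(x_k(\lambda^{-2/3}t)-\bE x_1(0)\big)\longrightarrow Y_k^1(t)-\bE Y_1^1(0)
\]
in law, locally uniformly in $(k,t)$.
\end{thm}

The range $n\le\lambda^{-2}$ includes the macroscopic regime $\lambda\asymp1/n$. There the top curve has Tracy--Widom $\beta$ fluctuations of order $n^{1/3}$.

\section{Preliminaries}\label{s:prelim}

\subsection{Log-Concave Measures}

We recall some standard facts. Marginals and weak limits of log-concave laws are log-concave. If a real log-concave variable satisfies $\bP(|\xi|\ge b)\le1/4$, then $\bP(|\xi|\ge yb)\le Ce^{-y/C}$. For such variables, convergence in law therefore implies convergence of moments. If $h$ is log-concave and integrable on $(0,\infty)$, then
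\begin{equation}\label{e:borell}
p\mapsto\frac1{\Gamma(p)}\int_0^\infty r^{p-1}h(r)\,\rd r\quad\text{is log-concave on }(0,\infty),
\end{equation}
by \cite{Bo}. We also use two inequalities of Brascamp and Lieb \cite[Theorems 4.1 and 5.1]{BL}, which extend to path measures by discretizing time. Under a density $e^{-V}$ with $V$ convex,
\begin{equation}\label{e:BL1}
\Var\phi\le\bE\sup_h\frac{(\nabla\phi\cdot h)^2}{\nabla^2V(h,h)}.
\end{equation}
If a law has a log-concave density with respect to a Gaussian law $\bP_0$, then for linear $L$ and $p\ge1$,
\begin{equation}\label{e:BL2}
\bE|L-\bE L|^p\le\bE_0|L-\bE_0L|^p.
\end{equation}

\subsection{Coupling in a Box}

Set $F_{ij}=-w_{ij}'$, which is nonnegative, nonincreasing and convex. In case (C) we write $F(r)=2g/r^3$. For an ensemble with tilt $s$, define the \emph{pressure} across the $k$-th gap and the \emph{acceleration} of the $k$-th curve by
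\begin{equation}\label{e:P}
P_k=P_k(G)=\sum_{i\le k<j}F_{ij}(X_i-X_j),\qquad P_0=0,\qquad f_k=s+P_{k-1}-P_k.
\end{equation}
The pressure is a nonincreasing function of the gaps, and $f_k-f_{k+1}=\Delta P_k$. We write $\bE_\Lambda$ for expectation given the exterior of $\Lambda=\{1,\dots,K\}\times(a,b)$.

\begin{lem}\label{l:ibp}
Let $X$ be Gibbs with tilt $s$, let $k\le K$, and let $\chi\in C_c^\infty((a,b))$. Set
\[
\Sigma=\int\big(\chi\,(sk-P_k)-\chi''S_k\big)\rd t.
\]
Then $\bE_\Lambda P_k$ is locally integrable on $(a,b)$, and $\bE_\Lambda[\Xi\Sigma]=0$ for every bounded function $\Xi$ of the curves outside the support of $\chi$. In case (T), we also have $\bE_\Lambda\Sigma^2=\int(k\chi'^2+\chi^2\bE_\Lambda P_k)\rd t$.
\end{lem}

\begin{proof}
Disintegrate the conditional law along the lines obtained by adding $r\chi$, $r\in\bR$, to each of $X_1,\dots,X_k$. On such a line $\Xi$ is constant, and the density $\varrho(r)$ is log-concave with $-\varrho'/\varrho=\Sigma$. In case (T) it is smooth and positive, so $\int\varrho'=0$ and $\int\varrho'^2/\varrho=\int(-\log\varrho)''\varrho$.

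In case (C) we may assume $\chi\ge0$ by linearity. Then $\varrho$ is positive and $C^1$ on a half line $(r_0,\infty)$, and the gap $G_k+r_0\chi$ vanishes at some time $t_0$. Every curve is locally absolutely continuous with respect to Brownian motion. By L\'evy's modulus of continuity, the square of this gap is thus at most $C|t-t_0|\log(1/|t-t_0|)$ near $t_0$. Its reciprocal is not integrable, so $\varrho(r)\to0$ as $r\downarrow r_0$, and again $\int\varrho'=0$.

In both cases $\Sigma$ has mean zero on each line. The term $\int\chi''S_k$ is integrable under $\bE_\Lambda$. Taking $\chi\ge0$ shows that $\int\chi P_k$ is integrable too, and the lemma follows.
\end{proof}

In the next statements, $X$ is Gibbs with tilt $s_*$, and for each $s$ in a countable set $\cQ$, $Y^s$ is some Gibbs ensemble with tilt $s$. A superscript $s$ marks quantities belonging to $Y^s$. We set
\[
D_k^s=X_k-Y_k^s,\qquad \mathbf f_k^s=f_k-f_k^s.
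\]
A function $\Phi(D)$ is \emph{admissible} if it depends on finitely many coordinates and is $C^2$ with bounded first and second derivatives.

\begin{lem}\label{l:box}
Fix the exteriors of all the ensembles. Their Gibbs laws in $\Lambda$ can be coupled so that $D$ is locally absolutely continuous on $(a,b)$ and
\begin{equation}\label{e:second}
\frac{\rd^2}{\rd t^2}\bE_\Lambda\Phi(D)=\bE_\Lambda\big[\nabla^2\Phi(D)(D',D')+\nabla\Phi(D)\cdot\mathbf f\big]
\end{equation}
in the sense of distributions, for every admissible $\Phi$ of the coordinates $k\le K$. For deterministic $\varphi$ with $\varphi''\in L^1$, the same holds with $(D,\mathbf f)$ replaced by $(D-\varphi,\mathbf f-\varphi'')$.
\end{lem}

\begin{proof}
First consider $X$ alone, in its natural filtration $(\mathcal F_t)$. On $[a,b']$ with $b'<b$, its law has finite entropy relative to Wiener measure. Hence \cite{Fo} gives $\rd X=u\,\rd t+\rd B$, where $B$ is an $(\mathcal F_t)$-Brownian motion and $u$ is adapted with $\bE_\Lambda\int_a^{b'}|u|^2<\infty$.

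Fix $a'>a$ and let $N_t=u_t-\int_{a'}^tf$. Let $t_0\ge a'$, and let $\Xi$ be bounded and $\mathcal F_{t_0}$-measurable. Lemma \ref{l:ibp} gives $\bE_\Lambda[\Xi\int\chi'N\,\rd t]=0$ whenever $\chi$ is supported in $(t_0,b)$. So $\bE_\Lambda[\Xi N_t]$ is constant for almost every $t>t_0$. Letting $t_0$ increase to $t$ through rational values shows that $N$ agrees at almost every time with a martingale.

The same holds for each $Y^s$. Couple the ensembles by giving them the same $B$ and making them conditionally independent given $B$. Then $D'$ is the difference of the drifts. If $\Xi^s$ is a bounded function of $Y^s$ up to time $t$, then $\bE_\Lambda[\Xi^s|B]$ depends only on $B$ up to time $t$, so it is $\mathcal F_t$-measurable. It follows that $N$ remains a martingale in the joint filtration, and the same is true for each $Y^s$.

The process $J=\nabla\Phi(D)$ is bounded and adapted, and $J'$ is locally square integrable. For almost every $t$, the martingale property gives
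\[
\bE_\Lambda[J_{t+\varepsilon}\cdot D'_{t+\varepsilon}-J_t\cdot D'_t]
=\bE_\Lambda[(J_{t+\varepsilon}-J_t)\cdot D'_{t+\varepsilon}]+\bE_\Lambda\Big[J_t\cdot\int_t^{t+\varepsilon}\mathbf f\Big].
\]
Divide by $\varepsilon$ and let $\varepsilon\to0$. The right side converges in $L^1_{\rm loc}(\rd t)$, which yields \eqref{e:second}. Subtracting $\varphi$ does not affect the argument.
\end{proof}

We record a computation that will be used twice. Fix $s$, and abbreviate $D_k=D_k^s$ and $\delta F_{ij}=F_{ij}(X_i-X_j)-F_{ij}(Y^s_i-Y^s_j)$. For numbers $\psi_k$ that vanish for $k>K$,
\begin{equation}\label{e:pairs}
\sum_k\psi_k\mathbf f_k^s=(s_*-s)\sum_k\psi_k-\sum_{i<j}\delta F_{ij}\,(\psi_i-\psi_j),\qquad\text{and}\qquad \delta F_{ij}\,(D_i-D_j)\le0.
\end{equation}

\begin{lem}\label{l:height}
In case (T), let $I=\{K+1\}$ and $R=0$. In case (C), let $I=\{K+1,\dots,2K\}$ and $R=\sum_{j>2K}F(X_{K+1}-X_j)$. Let $\varphi$ depend only on the exteriors, with $\varphi''\in L^1$ and $\varphi''\le s_*-s-R$. Assume $D_k\le\varphi$ at times $a$ and $b$ for $k\le K$, and $D_j\le\varphi$ on $[a,b]$ for $j\in I$. Then $D_k\le\varphi$ throughout $\Lambda$, under the coupling of Lemma \ref{l:box}.
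\end{lem}

\begin{proof}
Take a cutoff $\psi$ that vanishes on $(-\infty,0]$ and is positive elsewhere, with $\Psi(0)=0$. Apply \eqref{e:second} to $\Phi=\sum_{k\le K}\Psi(D_k-\varphi)$, and use \eqref{e:pairs} with $\psi_k=\psi(D_k-\varphi)\one_{k\le K}$. The pairs with $j\le K$ or $j\in I$ contribute nonnegative terms. The others contribute at least $-R\sum_k\psi_k$. Thus $\bE_\Lambda\Phi$ is convex. It is nonnegative, continuous, and zero at $a$ and $b$, so it vanishes.
\end{proof}

\subsection{Stationary Ensembles}

Let $\Lambda_T=\{1,\dots,T\}\times(-T,T)$. For a process $V$, define
\[
\Pi_T[V]=T^{-2}\int_{-T}^T(T-|t|)\,\bE_{\Lambda_T}V(t)\,\rd t.
\]
By \eqref{e:BL2}, the conditional variance of $X_k(0)$ is at most $T$. For a stationary Gibbs ensemble it follows that
\begin{equation}\label{e:bdry}
T^{-2}\big(|X_k(T)|+|X_k(-T)|+\bE_{\Lambda_T}|X_k(0)|\big)\to0\quad\text{in probability}.
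\end{equation}
This will replace moment assumptions.

\begin{lem}\label{l:balance}
If $X$ is stationary and Gibbs with tilt $s$, then $\bE P_k=sk$.
\end{lem}

\begin{proof}
By Lemma \ref{l:ibp}, $(\bE_{\Lambda_T}S_k)''=sk-\bE_{\Lambda_T}P_k$. Integrating against $T-|t|$ and using \eqref{e:bdry} gives $\Pi_T[P_k]\to sk$ in probability. For each $M$ we have $\bE[P_k\wedge M]\le\bE[\Pi_T[P_k]\wedge M]$, so $\bE P_k\le sk$. Hence the variables $\Pi_T[P_k]$ are uniformly integrable. Their mean is $\bE P_k$, which must equal $sk$.
\end{proof}

In case (C), the lemma gives $\bE G_k^{-3}\le Ck$. By Jensen's inequality this implies
\begin{equation}\label{e:inverse}
\bE(X_i-X_j)^{-3}\le(j-i)^{-4}\sum_{i\le m<j}\bE G_m^{-3}\le Cj\,(j-i)^{-3},\qquad i<j.
\end{equation}

\begin{prop}\label{p:coupling}
If $X$ and the $Y^s$ are stationary, then they have a jointly stationary coupling with the following property. Let $\Phi$ be convex and admissible. Let $Z$ be a vector valued $C^1$ function of the same coordinates, with $|(v\cdot\nabla)Z|^2\le\nabla^2\Phi(v,v)$ for all $v$. Then, for every $t\ne0$,
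\begin{equation}\label{e:convex}
0\le t^{-2}\,\bE|Z(D(t))-Z(D(0))|^2\le-\bE[\nabla\Phi(D)\cdot\mathbf f].
\end{equation}
\end{prop}

\begin{proof}
Sample the ensembles independently and resample them in $\Lambda_T$ by Lemma \ref{l:box}. Then shift time by an independent variable $\tau$ with density $(T-|t|)_+/T^2$. Each ensemble keeps its law, so these couplings are tight. Take a subsequential limit. It is jointly stationary, since the law of $\tau$ is asymptotically shift invariant.

By \eqref{e:second} and \eqref{e:bdry}, $\Pi_T[\nabla^2\Phi(D',D')]+\Pi_T[\nabla\Phi\cdot\mathbf f]\to0$ in probability. Choose events $E_T$, determined by the exteriors and of probability tending to one, on which this convergence is uniform. The marginal laws are fixed, and $\mathbf f$ is integrable by Lemma \ref{l:balance}. Approximating $\mathbf f$ in $L^1$ by bounded continuous functions, we find that $\bE[\one_{E_T}\Pi_T[\nabla\Phi\cdot\mathbf f]]$ tends to $\bE[\nabla\Phi\cdot\mathbf f]$ under the limit coupling. For $t>0$, the Cauchy--Schwarz inequality gives
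\[
\bE\big[\one_{E_T}\one_{|\tau|\le T-\sqrt T}\,|Z(D(\tau+t))-Z(D(\tau))|^2\big]\le(1+o(1))\,t^2\,\bE\big[\one_{E_T}\Pi_T[\nabla^2\Phi(D',D')]\big].
\]
Fatou's lemma now yields \eqref{e:convex}.
\end{proof}

The last lemma here shows that the Gibbs property survives edge limits.

\begin{lem}\label{l:closure}
Let $X^n$ be stationary ordered ensembles with a growing number of curves. Suppose they obey \eqref{e:gibbs} with a pair potential $w_n$, and with $U_n(x)$ in place of $sx$. Assume the following.
\begin{enumerate}
\item $U_n(x)\to sx$ locally uniformly, and $U_n(x)\ge-C(1+|x|)$.
\item $w_n\ge0$, and $r^2w_n(r)\to g$ uniformly on $[\delta,\infty)$ for each $\delta>0$.
\item $\bE(X^n_k-X^n_{k+1})^{-3}\le Ck$ for all $n$ and $k$.
\end{enumerate}
If $X^n\to X$ in law, locally uniformly, then $X$ is Gibbs with tilt $s$ in case (C).
\end{lem}

\begin{proof}
By \eqref{e:inverse}, $\bE(X_i^n-X_j^n)^{-2}\le Cj^{2/3}(j-i)^{-2}$, which is summable in $j$. The same holds for $X$ by Fatou's lemma. In particular, $X$ is strictly ordered at fixed times and has the summability required in (C).

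Fix a box, and realize the convergence almost surely. Write the bridges in Definition \ref{d:gibbs} as common centered bridges plus affine functions. Almost surely, the limiting bridges together with $X_{K+1}$ are either strictly ordered or violate the order strictly somewhere. In the second case the weights vanish for large $n$. In the first case each pair term converges, and the summable bound above makes the terms with large $j$ negligible. So the weights converge in probability. They are dominated by an exponential of the supremum norm of the bridges. Therefore the resampling kernels converge, and invariance under resampling passes to $X$. Strict order at all times follows from \eqref{e:gibbs}.
\end{proof}

\subsection{Estimates for the Reference Ensembles}

From now on $Y^s$ is the reference ensemble. We normalize the gaps by setting
\begin{align*}
&\sa=\tfrac13,&&\hG_k=k^{1/3}G_k,&&\gamma(s)=\tfrac23(3\pi/2)^{2/3}c_s&&\text{in case (C)},\\
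&\sa=0,&&\hG_k=G_k+\log k,&&\gamma(s)=-\log s&&\text{in case (T)}.
\end{align*}
In both cases $G_k-G_k^s=k^{-\sa}(\hG_k-\hG_k^s)$, and $\gamma$ is strictly convex and decreasing. We extend $\gamma$ to $[0,\infty]$ by continuity.

\begin{prop}\label{p:ref}
The ensemble $Y^s$ is stationary and Gibbs with tilt $s$, and it satisfies
\begin{equation}\label{e:incr}
\bE|Y_k^s(t)-Y_k^s(0)|^4\le3t^2.
\end{equation}
The sequences $\hG_k^s$ and $P_k^s/k$ are uniformly integrable. In case (T) they converge in $L^1$ to $\gamma(s)$ and $s$. In case (C),
\begin{equation}\label{e:LLN}
\lim_{M\to\infty}\limsup_{k\to\infty}\bE\bigg[\Big|\frac1M\sum_{j=1}^M\hG^s_{k+j}-\gamma(s)\Big|+\Big|\frac1M\sum_{j=1}^M\frac{P^s_{k+j}}k-s\Big|\bigg]=0.
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{p:ref} in case (T)]
The Gibbs property is proved in \cite{CH2}. By \cite{Ni}, $\mathcal H^{1/s}$ is given by logarithms of ratios of the partition functions of \cite{OW}. After division by their Gaussian factors, these are jointly stationary, by shear invariance of white noise.

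The ensemble is a limit of deterministic shifts of O'Connell's diffusion \cite{OC,CH2}. From a fixed starting point, that diffusion has density proportional to $\psi_0(x(T))\exp(-\int_0^T\sum_ie^{x_{i+1}-x_i})$ with respect to Wiener measure. The Whittaker function $\psi_0$ is an integral of a log-concave function, so this density is log-concave; see also \cite{Wu}. Hence $Y^s$ has log-concave marginals, and \eqref{e:BL2} holds for linear functions of its increments. The increments are centered by stationarity. This gives \eqref{e:incr}, and also $\bE(\int\chi''S^s_k)^2\le k\int\chi'^2$ for $\chi\in C_c^\infty(\bR)$.

Lemmas \ref{l:ibp} and \ref{l:balance} give $\bE\Sigma^2\le C_\chi k$. Therefore $k^{-1}\int\chi P^s_k\to s\int\chi$ in $L^2$. By \eqref{e:incr}, the processes $\log P_k^s=-G_k^s$ are equicontinuous in probability, uniformly in $k$. Taking $\chi$ with small support shows that $P_k^s/k\to s$ in probability. The convergence holds in $L^1$ because $\bE P_k^s=sk$. That of $\hG_k^s$ holds in $L^1$ by log-concavity.
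\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ref} in case (C)]
By Brownian scaling it suffices to treat $s=\beta^2/8$. Run \eqref{e:DBM} at speed $\beta/2$. It is then the ground state process for the pair potential $g/r^2$ and the well $\beta^2\lambda^2/32$. In edge coordinates the well becomes $U_n(x)=sx+cn^{-2/3}x^2$, up to a constant. The proof of Lemma \ref{l:ibp} gives $\bE P_k=\sum_{i\le k}\bE U_n'(X_i)\le Ck$. So the Gibbs property follows from Lemma \ref{l:closure}. The ground state is log-concave, so \eqref{e:incr} follows from \eqref{e:BL2}.

The rigidity estimates of \cite{HZ} give
\begin{equation}\label{e:HZ}
\cA_k^\beta(0)+(3\pi k/2)^{2/3}\to0\quad\text{in probability}.
\end{equation}
By log-concavity, $\sum_{m<k}\bE G_m^s\sim(3\pi k/2)^{2/3}$. The gap comparison \cite[Lemma 2.10]{AH1} states that deleting the top particle of a Dyson Brownian motion enlarges the remaining gaps at all later times. Applied to the process started at zero, it gives $\bE G^s_{k+1}\le\bE G_k^s$ in the edge limit. The monotone density theorem then yields $\bE\hG_k^s\to\gamma(s)$.

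For finite $n$, the density of a gap is $r^\beta h(r)$ with $h$ log-concave. By \eqref{e:borell}, $\bE G^{-p}\le C_p(\bE G)^{-p}$ for $0<p<\beta+1$. Since $\beta>2$, we conclude that
\begin{equation}\label{e:moments}
\sup_k\bE\big[(\hG^s_k)^2+(\hG^s_k)^{-p}\big]<\infty\quad\text{for some }p>3.
\end{equation}
By \eqref{e:inverse}, the pairs with $j-i>L$ contribute at most $C/L$ to $\bE P_k^s/k$. Hence $\hG^s_k$ and $P_k^s/k$ are uniformly integrable. Each is approximated in $L^1$, uniformly in large $k$, by a function $\phi(\hG^s_{k-L},\dots,\hG^s_{k+L})$ with $\phi\in C_c^\infty((0,\infty)^{2L+1})$.

For the Gaussian $\beta$-ensemble, $\nabla^2V(h,h)\ge\beta\sum_m(h_m-h_{m+1})^2/G_m^2$. Thus \eqref{e:BL1} bounds the variance of a function $\Phi$ of the gaps by $\beta^{-1}\bE\sum_m(G_m\partial_m\Phi)^2$. The average of $M$ consecutive translates of $\phi$ therefore has variance at most $C_\phi/M$, and this bound passes to the limit. Together with $\bE\hG_k^s\to\gamma(s)$ and $\bE P_k^s=sk$, this gives \eqref{e:LLN}.
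\end{proof}

\section{Characterization of Stationary Gibbs Ensembles}\label{s:char}

Throughout this section, $X$ is stationary and Gibbs with tilt $s_*$. We take $\cQ=s_*\mathbb Q_{>0}$, and couple $X$ with $(Y^s)_{s\in\cQ}$ by Proposition \ref{p:coupling}. Theorem \ref{t:main} follows from the next proposition, which is proved in Section \ref{s:barrier}.

\begin{prop}\label{p:gaps}
Almost surely, $G_k=G_k^{s_*}$ for every $k$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}]
Adding a constant preserves \eqref{e:gibbs}, so one implication follows from Proposition \ref{p:ref}. For the other, write $Y=Y^{s_*}$. By Proposition \ref{p:gaps} and stationarity, the differences $X_k-Y_k$ coincide for all $k$, and $\mathbf f_1^{s_*}=0$. Apply \eqref{e:convex} with $\Phi=\Psi(D_1^{s_*})$ and $Z=\psi(D_1^{s_*})$, where $\psi$ is a strictly increasing cutoff. It shows that $X-Y$ is constant in time.

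By the ergodic theorem for $Y_1$, the limit $\zeta(X)=\lim_{T\to\infty}T^{-1}\int_0^TX_1$ exists, and $X-\zeta(X)$ has the law of $Y-\zeta(Y)$. The variable $\zeta(X)$ is shift invariant and is determined by the exterior of every box. Conditioning it to lie in a set of positive probability therefore gives another stationary Gibbs ensemble, to which the same conclusion applies. Hence $\zeta(X)$ is independent of $X-\zeta(X)$.

It remains to see that $\zeta(Y)$ is deterministic. In case (T), this is the spatial ergodicity of the narrow wedge solution plus its parabola \cite{CKNP}. In case (C), $Y_k(0)$ is the sum of $\zeta(Y)$ and an independent variable, so it follows from \eqref{e:HZ}.
\end{proof}

\subsection{Gap Comparison}

For $s\in\cQ$, define
\[
a_k^s=(G_k-G_k^s)_+,\qquad \alpha_k^s=\one_{G_k>G_k^s}\,\Delta(P-P^s)_k,\qquad Q_k^s=P_k(G^s)-P_k(G\vee G^s).
\]
Here $\alpha_k^s$ is the formal acceleration of $a_k^s$, and $0\le Q_k^s\le P_k^s$. Set also $d_k^s=-\bE\alpha_k^s$ and $r_k^s=\alpha_k^s+\Delta Q_k^s$. These two quantities measure sign changes of $G-G^s$ in time and in the index, respectively.

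\begin{lem}\label{l:kato}
We have $d_k^s\ge0$, $r_k^s\ge0$ and $\sum_k(d_k^s+\bE r_k^s)\le s$. Moreover, $\bE Q_k^s/k$ is nondecreasing in $k$.
\end{lem}

\begin{proof}
Let $\vartheta_\varepsilon$ be convex and $C^2$, zero on $(-\infty,0]$, with derivative one on $[\varepsilon,\infty)$. Apply \eqref{e:convex} to $\vartheta_\varepsilon(G_k-G_k^s)$ and let $\varepsilon\to0$. This gives $d_k^s\ge0$.

In case (T), $\Delta P_k=e^{-G_{k-1}}-2e^{-G_k}+e^{-G_{k+1}}$, with the first term absent for $k=1$. In case (C),
\begin{equation}\label{e:DP}
\Delta P_k=-2F(G_k)+\sum_{i<k}\phi(X_i-X_k)+\sum_{j>k+1}\phi(X_{k+1}-X_j),\qquad\phi(r)=F(r)-F(r+G_k),
\end{equation}
and $\phi$ is strictly decreasing. So in both cases $\Delta P_k$ is nonincreasing in each gap other than $G_k$. Now
\[
r_k^s=\begin{cases}\Delta P_k(G)-\Delta P_k(G\vee G^s)&\text{if }G_k>G_k^s,\\ \Delta P_k(G^s)-\Delta P_k(G\vee G^s)&\text{if }G_k\le G_k^s.\end{cases}
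\]
In each line the two configurations have the same $k$-th gap, so $r_k^s\ge0$.

The sequence $q_k=\bE Q_k^s$ therefore satisfies $\Delta q_k=d_k^s+\bE r_k^s\ge0$. Also $q_0=0$, and $0\le q_k\le sk$ by Lemma \ref{l:balance}. So $q$ is convex with slopes in $[0,s]$, which gives the remaining claims.
\end{proof}

For large $K$, set $\sH=K^{1-\sa}$. The top $K$ curves have natural height scale $\sH$ and time scale $\sH^{1/2}$. For $s<s'$ in $\cQ$ and $e\in C_c^\infty((0,\infty))$, define
\[
Z_K=\frac1\sH\sum_ke(k/K)\,(a_k^{s'}-a_k^s),\qquad W_K=\sum_ke(k/K)\,\Delta(Q^{s'}-Q^s)_k.
\]
Note that $a^{s'}-a^s=G\wedge G^s-G\wedge G^{s'}$. Thus both quantities are bounded in terms of the reference ensembles alone, however large or small the gaps of $X$ may be.

\begin{lem}\label{l:kinetic}
For any cutoff $\psi$ and any $t\ne0$, as $K\to\infty$,
\[
0\le t^{-2}\,\bE\big|\psi(Z_K(t\sH^{1/2}))-\psi(Z_K(0))\big|^2\le\bE[\psi(Z_K)W_K]+o(1).
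\]
\end{lem}

\begin{proof}
Write $Z_K=\sum_le_l(\xi_l)_+$, where each $\xi_l$ is a difference of gaps and each $e_l$ has the form $\pm e(k/K)/\sH$. Let $\alpha_l$ and $d_l$ be the corresponding terms above. Set
\[
Z^\varepsilon=\sum_le_l\vartheta_\varepsilon(\xi_l),\qquad\Phi=\Psi(Z^\varepsilon)+\|\psi\|_\infty\sum_l|e_l|\vartheta_\varepsilon(\xi_l).
\]
The last sum compensates the terms containing $\vartheta_\varepsilon''$, so
\[
\nabla^2\Phi(v,v)\ge\psi'(Z^\varepsilon)(v\cdot\nabla Z^\varepsilon)^2\ge(v\cdot\nabla\psi(Z^\varepsilon))^2.
\]
Apply \eqref{e:convex} and let $\varepsilon\to0$. The middle expression in the lemma is then at most
\[
-\sH\,\bE\Big[\psi(Z_K)\sum_le_l\alpha_l\Big]+\sH\|\psi\|_\infty\sum_l|e_l|d_l.
\]
Substitute $\alpha=r-\Delta Q$. The terms containing $r$ and $d$ are tails of the convergent series in Lemma \ref{l:kato}, so they are $o(1)$.
\end{proof}

\subsection{Local Equilibrium}

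The next lemma states that deep inside $X$, the local mean gap and the local mean pressure are those of one reference ensemble, with a random tilt $\sigma$.

\begin{lem}\label{l:local}
There are random variables $\sigma_k=\sigma_{k,K}\in(0,\infty)$ such that, for every $s\in\cQ$ and $e\in C_c((0,\infty))$,
\[
\frac1K\sum_ke(k/K)\big(\hG_k\wedge\hG_k^s-\gamma(\sigma_k\vee s)\big)\to0,\qquad
\frac1K\sum_ke(k/K)\Big(\frac{P_k(G\vee G^s)}k-\sigma_k\wedge s\Big)\to0
\]
in $L^1$ as $K\to\infty$. Each of the four sequences in these sums is uniformly integrable.
\end{lem}

\begin{proof}
In case (T), take $\sigma_k=P_k/k$. Then $\hG_k=\gamma(\sigma_k)$ and $P_k(G\vee G^s)=P_k\wedge P_k^s$, so the convergence holds termwise by Proposition \ref{p:ref}. Uniform integrability follows from that proposition and $\bE\sigma_k=s_*$.

In case (C), each sequence is bounded or dominated by a reference sequence, which gives uniform integrability. Consider a subsequential limit in law, as $k\to\infty$, of $(\hG_{k+j})_{j\in\mathbb Z}$ and of $(\hG^s_{k+j})_{j\in\mathbb Z}$ for all $s\in\cQ$. Denote it by $\mathbf g\in(0,\infty]^{\mathbb Z}$ and $\mathbf g^s\in(0,\infty)^{\mathbb Z}$; these ranges come from \eqref{e:inverse} and \eqref{e:moments}. The rescaled pressures converge jointly to the pressures of the limits, because distant pairs are uniformly negligible by \eqref{e:inverse}. We claim that almost surely, for each $s\in\cQ$,
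\begin{equation}\label{e:order}
\mathbf g\le\mathbf g^s\qquad\text{or}\qquad\mathbf g\ge\mathbf g^s.
\end{equation}
Otherwise there are $i\ne j$ such that $\mathbf g_i<\mathbf g_i^s$ and $\mathbf g_j>\mathbf g_j^s$ with positive probability. When $G_{k+i}<G_{k+i}^s$, formula \eqref{e:DP} writes $r_{k+i}^s$ as a sum of nonnegative differences of $\phi$. Keep one whose argument contains the gap of index $k+j$. Since $\phi$ is strictly decreasing and $F$ is homogeneous of degree $-3$, we get $\bE r_{k+i}^s\ge ck$ along the subsequence. This contradicts Lemma \ref{l:kato}.

Let $\langle\cdot\rangle$ denote the average over $1\le j\le M$, and define $\sigma$ by $\gamma(\sigma)=\langle\mathbf g\rangle$. By \eqref{e:order},
\[
\langle\mathbf g\wedge\mathbf g^s\rangle=\langle\mathbf g\rangle\wedge\langle\mathbf g^s\rangle,\qquad
\langle P(\mathbf g\vee\mathbf g^s)\rangle=\langle P(\mathbf g)\rangle\wedge\langle P(\mathbf g^s)\rangle.
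\]
For $r\in\cQ$, \eqref{e:order} also shows that $\langle\mathbf g\rangle>\langle\mathbf g^r\rangle$ implies $\langle P(\mathbf g)\rangle\le\langle P(\mathbf g^r)\rangle$, and likewise with both inequalities reversed. Use this for $r$ in a fine finite net of $(0,s+1]$, and apply \eqref{e:LLN}. As $M\to\infty$, the two displayed averages then approach $\gamma(\sigma\vee s)$ and $\sigma\wedge s$ in $L^1$. The errors are uniform over all subsequential limits.

Now let $M=M(K)\to\infty$ slowly, diagonally in $s\in\cQ$, and define $\gamma(\sigma_k)=M^{-1}\sum_{j=1}^M\hG_{k+j}$. The lemma holds if $\hG_k\wedge\hG_k^s$ and $P_k(G\vee G^s)/k$ are replaced by their block averages. This replacement costs $o(1)$, since $e$ is uniformly continuous and $M=o(K)$.
\end{proof}

From now on, $K$ runs along a subsequence on which $K^{-1}\sum_k\delta_{(k/K,\sigma_k)}$ converges vaguely in law on $(0,\infty)\times[0,\infty]$. Write the limit as $\rd\kappa\,\nu_\kappa(\rd\sigma)$, where the $\nu_\kappa$ are random probability measures.

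\subsection{A Liouville Theorem}

\begin{lem}\label{l:liouville}
There is a random probability measure $\nu$ such that $\nu_\kappa=\nu$ for almost every $\kappa$. It satisfies
\begin{equation}\label{e:fatou}
\bE\int\sigma\,\nu(\rd\sigma)\le s_*.
\end{equation}
Moreover, $Z_K(t\sH^{1/2})-Z_K(0)\to0$ in probability, for every $t\in\bR$ and every choice of $e,s,s'$.
\end{lem}

\begin{proof}
Let $\theta_r(\kappa)=\nu_\kappa([0,r])$. Sum by parts twice in $W_K$, and apply Lemma \ref{l:local} and Proposition \ref{p:ref}. We find that $W_K$ is uniformly integrable, and that jointly in law
\begin{equation}\label{e:limits}
Z_K\to\int_s^{s'}|\gamma'(r)|\int e(\kappa)\kappa^{-\sa}\theta_r(\kappa)\,\rd\kappa\,\rd r,\qquad
W_K\to\int_s^{s'}\!\!\int e''(\kappa)\,\kappa\,\theta_r(\kappa)\,\rd\kappa\,\rd r.
\end{equation}
The first limit is bounded by a constant. Take a cutoff $\psi$ equal to the identity on a neighborhood of its range. Lemma \ref{l:kinetic} shows that the product of the two limits has nonnegative mean. Divide by $(s'-s)^2$ and let $s'\downarrow s$. Since $\theta_r$ is right continuous in $r$, setting $e=\kappa\phi$ gives
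\begin{equation}\label{e:liou}
\bE\Big[\int\theta_s\,\phi\,\kappa^{1-\sa}\rd\kappa\ \int\theta_s\,(\kappa^2\phi')'\,\rd\kappa\Big]\ge0,\qquad\phi\in C_c^\infty((0,\infty)).
\end{equation}

Let $p=2/(1-\sa)$ and $d=p+2$, so that $d=5$ in case (C) and $d=4$ in case (T). View functions of $\kappa$ as radial functions of $y\in\bR^d$ through $\kappa=|y|^p$. Then \eqref{e:liou} becomes
\[
\bE\big[(\theta_s,\phi)\,(\theta_s,\Delta_y\phi)\big]\ge0,
\]
where $(\cdot,\cdot)$ is the Lebesgue pairing and $\Delta_y$ is the Laplacian on $\bR^d$. Since $0\le\theta_s\le1$ and $d>2$, cutting off near zero and infinity extends this to all radial Schwartz functions. Consequently $\tau\mapsto\bE(\theta_s,e^{\tau\Delta_y}\phi)^2$ is nondecreasing. If $\int_{\bR^d}\phi=0$, then $e^{\tau\Delta_y}\phi\to0$ in $L^1$ as $\tau\to\infty$, and so $(\theta_s,\phi)=0$ almost surely. Thus $\theta_s$ is constant in $\kappa$ for each $s\in\cQ$, which proves the first claim.

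The bound \eqref{e:fatou} follows from Lemma \ref{l:local} and $\bE P_k(G\vee G^s)\le\bE P_k=s_*k$, by letting $s\to\infty$. Finally, $\int e''\kappa\,\rd\kappa=0$, so the second limit in \eqref{e:limits} vanishes. Lemma \ref{l:kinetic} and stationarity now give the last claim.
\end{proof}

\subsection{Proof of Proposition \ref{p:gaps}}\label{s:barrier}

The inequality \eqref{e:fatou} could be strict if rare events carried part of the pressure. We exclude this with a barrier. If the deep gaps were too large on average, the deep curves could not hold up the top curve.

\begin{lem}\label{l:barrier}
Almost surely, $\int\gamma(\sigma)\,\nu(\rd\sigma)\le\gamma(s_*)$.
\end{lem}

\begin{proof}
Suppose not. Then there are $s_0,s_1\in\cQ$ with $s_1<s_*$, and $\eta\in(0,1)$, such that
\[
\bP(\Theta>2\eta)>0,\qquad\text{where}\quad\Theta=\int\gamma(\sigma\vee s_0)\,\nu(\rd\sigma)-\gamma(s_1).
\]
Write $Y=Y^{s_1}$ and $D=X-Y$. Below, $o(1)$ denotes a variable tending to zero in probability.

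\emph{Step 1: fixed times.} We have
\[
D_1-D_k\ge V_k:=\sum_{m<k}(G_m\wedge G_m^{s_0}-G_m^{s_1}).
\]
The summands, multiplied by $m^{\sa}$, are uniformly integrable. So the functions $\kappa\mapsto V_{\lfloor\kappa K\rfloor}/\sH$ are asymptotically equicontinuous in probability on $[0,4]$. By Lemmas \ref{l:local} and \ref{l:liouville}, they converge in law to $\Theta\kappa^{1-\sa}/(1-\sa)$.

We claim that they change by $o(1)$ between times $0$ and $t\sH^{1/2}$, for fixed $t$. It suffices to check this for the summands tested against $e(m/K)/\sH$. For $s'>s_0$, write
\[
G\wedge G^{s_0}-G^{s_1}=(a^{s'}-a^{s_0})+(G^{s'}-G^{s_1})-(G^{s'}-G)_+.
\]
The first term changes by $o(1)$, by Lemma \ref{l:liouville}. The second has a deterministic limit, by Proposition \ref{p:ref}. For the third, $\limsup_m\bE(\hG_m^{s'}-\hG_m)_+$ is at most $\gamma(s')$ in case (C), and at most $s_*/s'$ in case (T). Letting $s'\to\infty$ proves the claim.

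The events $E_K=\{V_K(0)>2\eta\sH\}$ have probability bounded away from zero for large $K$. Since $D_1$ is stationary, on $E_K$ we have for each fixed $t$
\begin{equation}\label{e:fixed}
D_k(t\sH^{1/2})\le\sH\big(o(1)-\eta\,(k/K)^{1-\sa}\big),\qquad\text{uniformly in }k\le4K.
\end{equation}

\emph{Step 2: all times.} Take a cutoff $\psi$ equal to the identity on $[-\sH,\sH]$, with $\|\psi\|_\infty\le2\sH$. Apply \eqref{e:convex} to $\Phi=\sum_{k\le4K}\Psi(D_k)$ and $Z=(\psi(D_k))_{k\le4K}$. In \eqref{e:pairs}, the pairs with $j\le4K$ contribute nonnegative terms. So the right side of \eqref{e:convex} is at most
\[
\|\psi\|_\infty\big(4K(s_*-s_1)+\bE P_{4K}+\bE P^{s_1}_{4K}\big)\le CK\sH.
\]
It follows that the functions $h_k(t)=\psi(D_k(t\sH^{1/2}))/\sH$ are absolutely continuous, with $\sum_{k\le4K}\bE\int_{-1}^1h_k'^2\le CK$.

Fix a small $\varepsilon>0$, and divide $[K,4K]$ into intervals of length $\varepsilon K$. From each, select an index $j$ with $\bE\int_{-1}^1h_j'^2\le C/\varepsilon$. The selected functions are equicontinuous in probability. Hence \eqref{e:fixed} gives, on $E_K$ and for each selected $j$,
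\[
\sup_{|t|\le\sH^{1/2}}D_j(t)\le\sH\,(o(1)-\eta).
\]
Let $K'+1$ be the smallest selected index, and let $\Lambda=\{1,\dots,K'\}\times(-\sH^{1/2},\sH^{1/2})$. Define $I$ and $R$ for this box as in Lemma \ref{l:height}.

In case (C), each $j'\in I$ satisfies $j\le j'\le j+2\varepsilon K$ for some selected $j$. Since the curves are ordered, $D_{j'}\le D_j+Y_j-Y_{j+\lceil2\varepsilon K\rceil}$. The last difference is at most $(C\varepsilon+o(1))\sH$ at time zero by \eqref{e:LLN}, and at all $|t|\le\sH^{1/2}$ by \eqref{e:incr} and Kolmogorov's criterion. Taking $\varepsilon$ small, we conclude in both cases that
\begin{equation}\label{e:bottom}
D_j(t)\le-\eta\sH/2\qquad\text{for all $j\in I$ and $|t|\le\sH^{1/2}$},
\end{equation}
on $E_K$ apart from an event of vanishing probability.

\emph{Step 3: resampling.} Let $\rho\ge0$ solve $\rho''=-R$ with $\rho(\pm\sH^{1/2})=0$. By \eqref{e:inverse}, $\bE R\le C/K$, so $\bE\rho(0)\le C\sH/K$. Set
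\[
\varphi(t)=\delta(2t^2-\sH)+\rho(t),\qquad\delta=\tfrac14\min\{\eta,\,s_*-s_1\}.
\]
Then $\varphi''\le s_*-s_1-R$, $\varphi\ge-\delta\sH$, and $\varphi(\pm\sH^{1/2})=\delta\sH$. By \eqref{e:fixed} and \eqref{e:bottom}, the exteriors of $X$ and $Y$ satisfy the hypotheses of Lemma \ref{l:height} with probability bounded away from zero. Resample both ensembles in $\Lambda$ by Lemma \ref{l:box}, which preserves the law of each. With probability bounded away from zero, the new ensembles satisfy
\[
X_1(0)-Y_1(0)\le-\delta\sH+\rho(0).
\]
The right side tends to $-\infty$ in probability, whereas the laws of $X_1(0)$ and $Y_1(0)$ do not depend on $K$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gaps}]
Jensen's inequality and Lemma \ref{l:barrier} give
\[
\gamma\Big(\int\sigma\,\rd\nu\Big)\le\int\gamma\,\rd\nu\le\gamma(s_*).
\]
Since $\gamma$ is decreasing, $\int\sigma\,\rd\nu\ge s_*$ almost surely. By \eqref{e:fatou} equality holds, and strict convexity forces $\nu=\delta_{s_*}$. Lemma \ref{l:local} and $\bE P_k^{s_*}=s_*k$ now give $K^{-1}\sum_ke(k/K)\,\bE Q_k^{s_*}/k\to0$ along the subsequence.

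By Lemma \ref{l:kato}, $\bE Q_k^{s_*}/k$ is nonnegative and nondecreasing, so it vanishes for all $k$. Since $P_k$ is strictly decreasing in $G_k$, this means $G\le G^{s_*}$. Then $P_k\ge P_k^{s_*}$, and both have mean $s_*k$. Hence they are equal, and so are the gaps.
\end{proof}

\section{Edge Rigidity and Universality}\label{s:univ}

In this section we prove Theorem \ref{t:univ}. Set $X_k(t)=\lambda^{1/3}x_k(\lambda^{-2/3}t)$ for $k\le n+1$. This ensemble has tilt one and pair potential $w_\lambda(r)=\lambda^{-2/3}w(\lambda^{-1/3}r)$. By Assumption \ref{a:w} and convexity,
\begin{equation}\label{e:wl}
w_\lambda\ge cr^{-2},\quad -w_\lambda'\ge cr^{-3},\quad w_\lambda''\ge cr^{-4}\quad\text{for }r>0;\qquad -w_\lambda'\le Cr^{-3}\quad\text{for }r\ge\lambda^{1/3}.
\end{equation}
All constants below depend only on $w$.

The ground state $\Omega$ is log-concave \cite[Theorem 6.1]{BL}, and hence so is the law of $X$. In particular, \eqref{e:BL2} applies to its increments, which are centered. Define $P_k$ by \eqref{e:P}, including the wall $j=n+1$. The proof of Lemma \ref{l:ibp} applies to $w_\lambda$ and gives $\bE P_k=k$. Therefore \eqref{e:inverse} holds for $X$.

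We need only a crude upper bound on the gaps.

\begin{lem}\label{l:gap}
For $k\le n\le\lambda^{-2}$, we have $\bE G_k^4\le Ck^{-2/3}$.
\end{lem}

\begin{proof}
We will choose $\varepsilon$ small, then $A$ large, then $B$ large. Set $\tau=Ak^{-1/3}$ and $b=Bk^{-1/6}$, so that $b\ge\lambda^{1/3}$. Let $\chi(t)=\chi_0(t/\tau)$, where $\chi_0\in C_c^\infty((0,1))$ takes values in $[0,1]$ and has integral $1/2$. Let $\widetilde P=\sum_{i\le k<j}(X_i-X_j)^{-3}$, and consider the event
\[
E=\Big\{\min_{[0,\tau]}G_k\ge2b,\quad\int_0^\tau\widetilde P\,\rd t\le\varepsilon k\tau,\quad\Big|\int\chi''S_k\,\rd t\Big|\le\varepsilon k\tau\Big\}.
\]
Starting from $E$, lower the top $k$ curves by $u\chi$, where $0\le u\le u_0=12/(k\tau)\le b$. Each distance across the $k$-th gap stays above $b$ and is at most halved. By \eqref{e:wl}, the quantity $\Sigma$ of Lemma \ref{l:ibp} satisfies
\[
\Sigma\ge k\tau/2-C\varepsilon k\tau-Cu_0k/\tau\ge k\tau\,(1/2-C\varepsilon-CA^{-3})\ge k\tau/4
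\]
throughout. Translation by $-u_0\chi$ thus multiplies the density along the line by at least $e^3$. Hence $\bP(E)\le e^{-3}$.

By \eqref{e:BL2}, $G_k$ oscillates by more than $b$ on $[0,\tau]$ with probability at most $CA/B^2$. Also $\bE(\int\chi''S_k)^2\le Ck/\tau$. Grouping the pairs according to $m=j-i$ and using \eqref{e:inverse},
\[
\bE[\widetilde P\one_{G_k\ge b}]\le\sum_{m\ge1}(m\wedge k)\min\Big\{\frac1{b^3},\frac{C(k+m)}{m^3}\Big\}\le Ck\sum_{m\ge1}\min\Big\{\frac m{B^3},\frac1{m^2}\Big\}\le\frac{Ck}B.
\]
Together with Markov's inequality, these estimates give
\[
\bP(G_k\ge3b)\le e^{-3}+\frac{CA}{B^2}+\frac C{\varepsilon^2A^3}+\frac C{\varepsilon B}\le\frac14.
\]
The lemma follows from log-concavity of $G_k$.
\end{proof}

For $h=(h_k(t))$, let $L_{K,T}(h)$ be the average of $h_k(t)$ over $k\le K$ and $0\le t\le T$. Abbreviate $L_K=L_{K,K^{2/3}}$.

\begin{lem}\label{l:var}
For $K\le n\le\lambda^{-2}$, we have $\Var L_K(X)\le CK^{-1/3}$.
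\end{lem}

\begin{proof}
Work on the time interval $[0,n^{2/3}]$. By \eqref{e:wl}, the Hessian of the action in the direction $h$ is at least a constant times
\[
\mathcal E(h)=\int\sum_{k\le n}\big(h_k'^2+G_k^{-4}(h_k-h_{k+1})^2\big)\rd t,\qquad h_{n+1}=0.
\]
Let $K'=2K\wedge n$, $T=K^{2/3}$ and $T'=K'^{2/3}$. The Cauchy--Schwarz inequality gives
\[
|L_{K,T}(h)-L_{K,T'}(h)|^2\le\frac{CT}K\,\mathcal E(h),\qquad
|L_{K,T'}(h)-L_{K',T'}(h)|^2\le\frac C{T^2}\Big(\int_0^{T'}\sum_{k\le K'}G_k^4\,\rd t\Big)\mathcal E(h).
\]
By Lemma \ref{l:gap}, both prefactors have mean at most $CK^{-1/3}$. So \eqref{e:BL1} yields $\Var(L_K-L_{K'})\le CK^{-1/3}$. Since $h_{n+1}=0$, the second estimate with $K=n$ also bounds $|L_n(h)|^2$, so $\Var L_n\le Cn^{-1/3}$. Summing the standard deviations over dyadic scales proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:univ}]
Lemma \ref{l:var} with $K=1$, and \eqref{e:BL2} for the increments of $X_1$, give $\Var X_1(0)\le C$. Log-concavity then yields \eqref{e:rigid}.

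Together with Lemma \ref{l:gap} and the bound $\bE|X_k(t)-X_k(0)|^4\le3t^2$, this shows that $X-\bE X_1(0)$ is tight. By Lemma \ref{l:closure}, any subsequential limit is stationary and Gibbs with tilt one for the potential $g/r^2$. Since $g=\beta(\beta-2)/4$, Theorem \ref{t:main} identifies the limit as $Y^1+\zeta$, with $\zeta$ independent of $Y^1$. By independence and Lemma \ref{l:var}, $\Var\zeta\le CK^{-1/3}$ for every $K$, so $\zeta$ is deterministic. The top curve of the limit has mean zero by \eqref{e:rigid}. Hence $\zeta=-\bE Y_1^1(0)$, and the theorem follows.
\end{proof}

\end{document}
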